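\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\bar{\QQ}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\m}{\mathrm{m}}
\newcommand{\e}{\epsilon}
\newcommand{\z}{\zeta}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\tors}{{\textup{tors}}}

\begin{document}

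\title[Periodic Points and Torsion in Abelian Towers]
{Periodic Points and Homology Torsion in Abelian Towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma_1\supset\Gamma_2\supset\cdots$ be subgroups of finite index in
$\ZZ^d$ with trivial intersection. We prove that the $\Gamma_i$-periodic points
of every Noetherian algebraic $\ZZ^d$-action of completely positive entropy
become equidistributed. We also prove that homology torsion grows exponentially
in the corresponding covers of a finite complex whenever the Alexander
polynomial has positive logarithmic Mahler measure. Nothing is assumed about
zeros on the unit torus or about the shape of the $\Gamma_i$. In a
$\ZZ_p$-tower, the growth rate is within $\e$ of the Mahler measure at all but
$O(\log K)$ of the first $K$ levels.
\end{abstract}

\subjclass[2020]{Primary: 37A44; Secondary: 11G50, 11R06, 57M10}
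\keywords{periodic point, homology torsion, Mahler measure, torsion point}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A \emph{Noetherian algebraic $\ZZ^d$-action} is the action of $\ZZ^d$ on the
Pontryagin dual $\hat M$ of a finitely generated module $M$ over the ring
\[
  R=\ZZ[x_1^{\pm1},\ldots,x_d^{\pm1}].
\]
For a subgroup $\Gamma\subseteq\ZZ^d$ of finite index, let $I_\Gamma$ be the
ideal generated by the $x^m-1$ with $m\in\Gamma$. The group $\Fix(\Gamma)$ of
$\Gamma$-periodic points is dual to $M/I_\Gamma M$, so its number of connected
components is
\[
  t_M(\Gamma)=\bigl|(M/I_\Gamma M)_\tors\bigr|.
\]
The same numbers measure torsion in the homology of finite abelian covers.

Their size is governed by the \emph{Alexander polynomial} $\Delta_M=\prod
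f^{e_f}$. Here $f$ runs over the irreducible elements of $R$ up to units, and
$e_f$ is the length of the torsion submodule of the localization $M_{(f)}$. We
write $\delta(\Gamma)$ for the length of a shortest non-zero vector of
$\Gamma$, and $\m(f)=\int_{\TT^d}\log|f|$ for the logarithmic Mahler measure.

\smallskip\noindent
\textbf{Theorem}.\enspace (Le~\cite{Le}) For every finitely generated $M$,
\begin{equation}
  \label{eqn:Le}
  \limsup_{\delta(\Gamma)\to\infty}
  \frac{\log t_M(\Gamma)}{[\ZZ^d:\Gamma]}=\m(\Delta_M).
\end{equation}

One expects the upper limit to be a limit, and the periodic points to be
equidistributed when the action has completely positive entropy; see
\cite{Dim,DH,LSV,Schmidt}. But~\eqref{eqn:Le} gives no lower bound along a
sequence that is handed to us. For $d\ge2$ this leaves two basic questions about
such a sequence. Do the periodic points fill out $\hat M$? Does the torsion grow
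exponentially?

We answer both questions for nested sequences, which are the usual setting for
approximation problems in topology~\cite{Lueck}.

\begin{definition}
A \emph{tower} is a sequence $\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ of
subgroups of finite index in $\ZZ^d$ with $\bigcap\Gamma_i=0$. It is a
\emph{$\ZZ_p$-tower}, for a prime $p$, if $\ZZ^d/\Gamma_i$ is cyclic of order
$p^i$ for every $i$.
\end{definition}

\begin{theorem}
\label{theorem:equi}
Let $\hat M$ be a Noetherian algebraic $\ZZ^d$-action of completely positive
entropy, and let $(\Gamma_i)$ be a tower. Then the Haar measure of
$\Fix(\Gamma_i)$ converges weakly to the Haar measure of $\hat M$.
Equivalently,
\[
  \bigcap_{i\ge1}I_{\Gamma_i}M=0.
\]
\end{theorem}

\begin{theorem}
\label{theorem:growth}
Let $M$ be a finitely generated $R$-module, and let $(\Gamma_i)$ be a tower.
\begin{itemize}
\item[\textup{(a)}] If $\m(\Delta_M)>0$, then
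\[
  \liminf_{i\to\infty}\frac{\log t_M(\Gamma_i)}{[\ZZ^d:\Gamma_i]}>0.
\]
\item[\textup{(b)}] If $(\Gamma_i)$ is a $\ZZ_p$-tower and $\e>0$ is fixed, then
as $K\to\infty$,
\[
  \#\Bigl\{i\le K:\bigl|p^{-i}\log t_M(\Gamma_i)-\m(\Delta_M)\bigr|>\e\Bigr\}
  =O(\log K).
\]
In particular, the upper limit~\eqref{eqn:Le} is attained along every
$\ZZ_p$-tower.
\end{itemize}
\end{theorem}

\begin{corollary}
\label{corollary:homology}
Let $X$ be a finite connected CW complex with a surjection $\pi_1(X)\to\ZZ^d$.
Let $\tilde X$ be the associated cover, let $X_\Gamma=\tilde X/\Gamma$, and let
$\Delta$ be the Alexander polynomial of $H_j(\tilde X,\ZZ)$. For every tower
$(\Gamma_i)$, the order of $H_j(X_{\Gamma_i},\ZZ)_\tors$ grows exponentially in
the degree of the cover if and only if $\m(\Delta)>0$. In a $\ZZ_p$-tower these
orders satisfy Theorem~\textup{\ref{theorem:growth}(b)}.
\end{corollary}

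\begin{example}
Let $f=x+x^{-1}+y+y^{-1}-3$, which vanishes on an oval in $\TT^2$ and is the
standard test case for these problems~\cite{DH,Silverman}. Let
$a\in\ZZ_2\smallsetminus\QQ$ and
\[
  \Gamma_i=\bigl\{(m_1,m_2):m_1+am_2\equiv0\pmod{2^i}\bigr\}.
\]
Then Theorems~\ref{theorem:equi} and~\ref{theorem:growth} apply to $M=R/(f)$ for
every $a$. The earlier theorems recalled in Section~\ref{section:history} do
not cover this case.
\end{example}

The proofs come down to estimating products of the following kind.

\begin{definition}
For a non-zero $f\in R$ and a finite set $S$ of torsion points of
$\GG_m^d=(\CC^*)^d$, the \emph{torsion product} of $f$ over $S$ is
\[
  W(f,S)=\prod_{\z\in S,\ f(\z)\ne0}|f(\z)|.
\]
We call $f$ \emph{non-degenerate} if it has at least two terms and every
irreducible component of $\{f=0\}\subset\GG_m^d$ has a finite stabilizer.
\end{definition}

We identify $\Gamma$ with the finite group
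$G=\{\z:\z^m=1\text{ for all }m\in\Gamma\}$, and we put
$\delta(G)=\delta(\Gamma)$. The obstacle to bounding $W(f,G)$ from below is easy
to describe. At a point $\z$ of order $n$, nobody can at present exclude that
$0<|f(\z)|<e^{-cn}$. When $G$ is cyclic, one such factor could cancel all of the
others.

We do not exclude such points either. We show that they repel one another: two
of them in the same group $G$ have the same order up to a bounded factor
(Theorem~\ref{theorem:repulsion}). If $G$ has two large Galois stable subsets
whose orders are sufficiently different, then one of them is free of bad points.
The product over that subset has the expected size, and it divides $W(f,G)$. This
gives our main estimate, in which the groups need not be nested.

\begin{theorem}
\label{theorem:product}
Let $f\in R$ be non-degenerate. There is an integer $D\ge1$ such that for every
prime power $q\nmid D$,
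\[
  \log W(f,G)\ge\bigl(q^{-d}\,\m(f)-o(1)\bigr)|G|
\]
as $\delta(G)\to\infty$ through finite subgroups of $\GG_m^d$ whose exponent is
divisible by $q$.
\end{theorem}

The argument has three parts:
\begin{itemize}
\item repulsion of very small values, in Section~\ref{section:repulsion};
\item control of the other values and growth of torsion products, in
Sections~\ref{section:others} and~\ref{section:towers};
\item the passage from products to modules, in Sections~\ref{section:gcd}
and~\ref{section:modules}.
\end{itemize}
We stress that we do not prove that~\eqref{eqn:Le} is a limit, and that our
method says nothing about subgroups of prime index; see
Section~\ref{section:questions}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Some Remarks on Earlier Work}
\label{section:history}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

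For $d=1$, small values are excluded by Gelfond's theorem on linear forms in two
logarithms. For $d\ge2$, Lind, Schmidt, and Ward~\cite{LSW} found the growth
rate for expansive actions, and Ward~\cite{Ward} treated the distribution of
their periodic points. Schmidt~\cite{Schmidt} proved~\eqref{eqn:Le} for torsion
modules, Silver and Williams~\cite{SW} applied it to links, and Le~\cite{Le}
proved it in general.

Results on the limit restrict either the polynomial or the subgroups. Lind,
Schmidt, and Verbitskiy~\cite{LSV} allow all subgroups, but they need $f$ to be
atoral, which roughly means that its zeros on $\TT^d$ have codimension at least
two. Dimitrov and Habegger~\cite{DH} refine this to Galois orbits. The
hypothesis fails for a symmetric polynomial that changes sign on $\TT^d$, as
Alexander polynomials of links often do. Dimitrov~\cite{Dim} allows all $f$, and
obtains both growth and equidistribution, for the subgroups $n\ZZ^d$. The growth
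statement for these subgroups also follows from Habegger's counting
theorem~\cite{Hab}. There the group has $n^d$ elements, so a few factors of size
$e^{-cn}$ are harmless.

The closest predecessor of Theorem~\ref{theorem:repulsion} is Dimitrov's bound
for the \emph{number} of $n$-torsion points that are exponentially close to a
hypersurface. It too is proved on a power of the hypersurface. For towers we need
to know how these points are related to each other. The device of restricting to
a one-parameter subgroup of small degree is due to Duke~\cite{Duke}. It was
combined with the theorem of Bombieri, Masser, and Zannier~\cite{BMZ}
in~\cite{DH,HabGauss}. Whether exponentially small values occur at all is
Myerson's problem~\cite{Myerson}. Recently Cheng~\cite{Cheng} has excluded them
for sums of a fixed number of distinct roots of unity of prime order, assuming a
uniform $abc$ conjecture.

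%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic Properties of Torsion Products}
\label{section:basic}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use the notation of Table~\ref{table:notation} throughout. A point $\z$ is
\emph{$\Sigma$-generic} if $\z^m\ne1$ for every $m\in\Sigma$. The symbol
$o(\,\cdot\,)$ refers to $\delta(G)\to\infty$, which holds along every tower. A
\emph{torsion coset} is a translate of a subtorus by a torsion point.

\begin{table}[ht]
\begin{tabular}{|c@{\quad}l|}\hline
$\|f\|$& the sum of the absolute values of the coefficients of $f$\\
$\ee(\theta)$& the point $(e^{2\pi i\theta_1},\ldots,e^{2\pi i\theta_d})$\\
$\mu_n$& the group of $n$th roots of unity\\
$G$& a finite subgroup of $\GG_m^d$\\
$\Sigma$& a finite set of non-zero integer vectors\\
$G_\Sigma$& the set of $\Sigma$-generic points of $G$\\ \hline
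\end{tabular}
\smallskip
\caption{Notation}
\label{table:notation}
\end{table}

\begin{proposition}
\label{proposition:basic}
Let $f\in R$ be non-zero.
\begin{itemize}
\item[\textup{(a)}] If $S'\subseteq S$ are Galois stable, then $W(f,S')$ and
$W(f,S)$ are positive integers, the first divides the second, and the quotient
is at most $\|f\|^{|S\smallsetminus S'|}$.
\item[\textup{(b)}] The uniform measure on $G$ tends to Haar measure on $\TT^d$
as $\delta(G)\to\infty$, and $|G\smallsetminus G_\Sigma|=o(|G|)$ for each fixed
$\Sigma$.
\item[\textup{(c)}] There is a $\Sigma$ such that $f$ vanishes at no
$\Sigma$-generic torsion point.
\item[\textup{(d)}] $\log W(f,G)\le(\m(f)+o(1))|G|$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) For subgroups, the integrality and divisibility are
\cite[Proposition~1]{Silverman}, and the argument is the same here. The product
of the non-zero values of $f$ over a Galois stable set is a non-zero rational
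algebraic integer. Apply this to $S'$ and to $S\smallsetminus S'$.

(b) The character $x^m$ has mean zero on $G$ if $0<|m|<\delta(G)$. Its order on
$G$ is at least $\delta(G)/|m|$, which bounds the size of its kernel.

(c) This is a case of Laurent's theorem~\cite{Laurent}.

(d) Apply~(b) and~(c) to the continuous function $\max(\log|f|,-T)$, and let
$T\to\infty$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Repulsion of Very Small Values}
\label{section:repulsion}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{theorem}
\label{theorem:repulsion}
Let $f\in R$ be non-degenerate. There are a finite set $\Sigma$, a constant
$C>0$, and an integer $D\ge1$ such that for every $n\ge1$, the set
\[
  E_n=\bigl\{\z\in(\mu_n^d)_\Sigma:|f(\z)|<\exp(-Cn^{1-1/(2d)})\bigr\}
\]
has at most $D$ elements and satisfies
\[
  \ord(\z')\bigm|D\cdot\ord(\z)\quad\text{for all $\z,\z'\in E_n$.}
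\]
\end{theorem}

The pair $(\z,\z')$ is close to a variety of codimension two, and in that
codimension the norm bound can be improved. The improvement rests on the
following result.

\begin{theorem}[{Bombieri, Masser, Zannier \cite[Theorems~1.5 and~1.6]{BMZ}}]
\label{theorem:BMZ}
Let $r\ge2$, and let $F_1,F_2\in\Qbar[y_1^{\pm1},\ldots,y_r^{\pm1}]$ be coprime.
There is a finite set $\Sigma\subset\ZZ^r\smallsetminus\{0\}$ such that no common
zero of $F_1$ and $F_2$ of the form
$\eta t^a=(\eta_1t^{a_1},\ldots,\eta_rt^{a_r})$, with $\eta$ a torsion point,
$a\in\ZZ^r$, and $t\in\CC^*$, is $\Sigma$-generic.
\end{theorem}

\begin{lemma}
\label{lemma:codim2}
With $F_1$, $F_2$, and $\Sigma$ as in Theorem~\textup{\ref{theorem:BMZ}}, there
is a constant $C$ such that every $\Sigma$-generic point $\xi$ of order $n$
satisfies
\[
  \max\bigl(|F_1(\xi)|,|F_2(\xi)|\bigr)\ge\exp(-Cn^{1-1/r}).
\]
\end{lemma}
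\begin{proof}
We may assume that the coefficients of $F_1$ and $F_2$ are integers of a number
field $K$. Implied constants depend only on $F_1$, $F_2$, $K$, and $\Sigma$.

The lattice $\{m\in\ZZ^r:\xi^m=1\}$ has index $n$. By Minkowski's second theorem
it has a sublattice $\Lambda$ of rank $r-1$ and covolume $\ll n^{1-1/r}$. Let
$a\in\ZZ^r$ be a primitive vector orthogonal to $\Lambda$, and let $e$ be the
index of $\Lambda$ in $a^\perp\cap\ZZ^r$. The latter lattice has covolume $|a|$,
so
\begin{equation}
  \label{eqn:ea}
  e|a|\ll n^{1-1/r}.
\end{equation}
The point $\xi^e$ is killed by $a^\perp\cap\ZZ^r$, so it lies in the subtorus
$\{t^a\}$. Thus $\xi=\eta\tau^a$, where $\eta^e=1$ and $\tau$ is a root of unity.

Let $p_j(t)$ be $F_j(\eta t^a)$ times a power of $t$, chosen so that $p_j$ is
either zero or a polynomial with $p_j(0)\ne0$. The $p_j$ have degree at most
some integer $L$ with $|a|\le L\ll|a|$. Their coefficients are integers of
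$K(\mu_e)$, and every conjugate of $p_j$ has $\|\cdot\|\ll1$. Put
\[
  w(t)=\prod_{m\in\Sigma}\bigl((\eta t^a)^m-1\bigr).
\]
Since $\xi$ is $\Sigma$-generic, $|w(\tau)|\ge n^{-|\Sigma|}$. By
Theorem~\ref{theorem:BMZ}, every common root of $p_1$ and $p_2$ in $\CC^*$ is a
root of $w$. In particular they are not both zero. Let $h$ be their monic
greatest common divisor.

If $k$ bounds the number of terms of $F_1$ and of $F_2$, then a non-zero $p_j$ has
no root of multiplicity $k$ or more. Hence $h$ divides $w^k$ in
$\CC[t^{\pm1}]$. Now $w^k$ has a bounded leading coefficient and $O(L)$ roots in
$\CC^*$, all on the unit circle. It follows that
\begin{equation}
  \label{eqn:h}
  \|h\|\le2^L
  \quad\text{and}\quad
  |h(\tau)|\ge n^{-k|\Sigma|}\exp(-O(L)).
\end{equation}

The equation $u_1p_1+u_2p_2=h$ has a solution in polynomials of degree at most
$L$. View it as a system of $2L+1$ linear equations, and let $s$ be a non-zero
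minor of the largest possible size of its matrix. Each column is a shifted
coefficient vector of $p_1$ or $p_2$. So by Hadamard's inequality, every conjugate
of the algebraic integer $s$ has absolute value at most $\exp(O(L))$. Its degree
is $O(e)$, whence $|s|\ge\exp(-O(eL))$. Cramer's rule now gives a solution with
$\|u_j\|\le\exp(O(eL))$. Evaluating at $\tau$ yields
\[
  |h(\tau)|\le\exp(O(eL))\max\bigl(|F_1(\xi)|,|F_2(\xi)|\bigr),
\]
and the lemma follows from~\eqref{eqn:ea} and~\eqref{eqn:h}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:repulsion}]
Let $V=\{f=0\}$, and let $\pi_1,\pi_2:\GG_m^{2d}\to\GG_m^d$ be the projections.
Call a torsion coset in $\GG_m^{2d}$ a \emph{correspondence} if it has dimension
$d$ and both projections map it onto $\GG_m^d$. We prove the following claim by
induction on the dimension $r$ of a torsion coset $H=\eta H_0$.

\smallskip\noindent
\emph{Claim.} There are $\Sigma$, $C$, and finitely many correspondences whose
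union contains $H\cap(E_n\times E_n)$ for every $n$.
\smallskip

The claim is preserved when $\Sigma$ and $C$ are enlarged. If some $\pi_j(H)$ is
a proper torsion coset, then it lies in the kernel of a character $x^m$ with
$m\ne0$. Putting $m$ in $\Sigma$ makes the intersection empty. So we may assume
that both projections are surjective. If $r=d$, then $H$ is itself a
correspondence.

Suppose that $r>d$. The functions $F_j=f\circ\pi_j$ on $H$ are non-zero, and we
check that they are coprime. If not, their zero sets have a common irreducible
component $Y$ of dimension $r-1$. The fibers of $\pi_2$ on $H$ have dimension
$r-d$, so the closure of $\pi_2(Y)$ is a component of $V$. Let $A$ be the identity
component of $H_0\cap\ker\pi_1$. It has dimension $r-d>0$, and it preserves $F_1$,
so it stabilizes $Y$. Since $\pi_2$ is injective on $A$, the infinite group
$\pi_2(A)$ stabilizes a component of $V$. This contradicts non-degeneracy.

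Identify $H$ with $\GG_m^r$ by translating by $\eta^{-1}$ and choosing
coordinates on $H_0$. A point of $H\cap(E_n\times E_n)$ becomes a point of order
at most $n\ord(\eta)$. As $2\le r\le2d$, Lemma~\ref{lemma:codim2} shows that for
$C$ large, this point lies in one of finitely many fixed proper algebraic
subgroups. These give finitely many torsion cosets of dimension $r-1$ in $H$, and
the inductive hypothesis applies to each. This proves the claim.

Now take $H=\GG_m^{2d}$, and consider one of the resulting correspondences
$\eta H_0$. Let $e=\ord(\eta)$, and let $k$ be the order of the finite group
$H_0\cap\ker\pi_1$. For a given $\z$ there are at most $k$ points
$(\z,\z')\in\eta H_0$. For each of them, $(\z,\z')^{e\ord(\z)}$ lies in
$H_0\cap\ker\pi_1$, so $\ord(\z')$ divides $ek\ord(\z)$. We let $D$ be a common
multiple of the numbers $ek$ that exceeds the sum of the numbers $k$.
\end{proof}

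%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Contribution of the Other Values}
\label{section:others}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $f=\sum c_mx^m$ is non-degenerate and has $k$ terms. We fix
$\Sigma$ and $D$ as in Theorem~\ref{theorem:repulsion}, and we enlarge $\Sigma$
so that Proposition~\ref{proposition:basic}(c) holds. Implied constants may
depend on $f$.

\begin{definition}
The \emph{exceptional set} of $G$ is
\[
  E(G)=\bigl\{\z\in G_\Sigma:|f(\z)|<\exp(-|G|^{1-1/(3d)})\bigr\}.
\]
\end{definition}

When $|G|$ is large we have $E(G)\subseteq E_{|G|}$, so $|E(G)|\le D$. Our goal
is to show that once these points are removed, the product is as large as
expected.

\begin{proposition}
\label{proposition:others}
Fix $q\ge1$. For each $G$, let $S$ be either a subgroup of $G$ that contains all
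$q$th powers of elements of $G$, or the complement of such a subgroup. Then
\[
  \sum_{\z\in(S\cap G_\Sigma)\smallsetminus E(G)}\log|f(\z)|
  \ge|S|\,\m(f)-o(|G|).
\]
\end{proposition}

We first isolate the part of $V=\{f=0\}$ that contains translates of
one-parameter subgroups. Let
\[
  Z=\bigl\{x\in\GG_m^d:\text{for some $u\in\RR^d\smallsetminus\{0\}$, we have
  $f(x\,\ee(tu))=0$ for all $t\in\RR$}\bigr\}.
\]
A vector $u\ne0$ partitions the support of $f$ according to the value of
$m\cdot u$, and only finitely many partitions $\mathcal P$ arise. For a block
$A\in\mathcal P$, put $f_A=\sum_{m\in A}c_mx^m$. Then $Z$ is the union of the
algebraic sets
\[
  Z_{\mathcal P}=\{x:f_A(x)=0\text{ for all }A\in\mathcal P\}\subseteq V.
\]
Each component of $Z_{\mathcal P}$ is stable under the infinite divisible group
$\ee(\RR u)$, so it is not a component of $V$. Hence $Z$ is empty or has
codimension at least two. The Laurent polynomial
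\[
  \Psi(x)=\prod_{\mathcal P}\sum_{A\in\mathcal P}f_A(x)f_A(x^{-1})\in R
\]
is non-negative on $\TT^d$, and its zero set there is $Z\cap\TT^d$.

Points near $Z$ will be handled by the first of the next two theorems, and points
very near $V$ but away from $Z$ by the second.

\begin{theorem}[{Lind, Schmidt, Verbitskiy \cite{LSV}; in this form
\cite[Theorem~1.2]{DH}}]
\label{theorem:LSV}
Let $\Psi\in R$ be non-zero, and suppose that its zeros on $\TT^d$ lie in an
algebraic set of codimension at least two. Then
$\log W(\Psi,G)=(\m(\Psi)+o(1))|G|$.
\end{theorem}

\begin{theorem}[{Habegger \cite[Theorem~2]{Hab}}]
\label{theorem:Hab}
Let $X\subset\RR^d$ be closed and definable in $\RR_{\mathrm{an}}$, and let
$X^{\mathrm{alg}}$ be the union of its connected semialgebraic subsets of
positive dimension. For each $\e>0$ there are $c\ge1$ and $0<\vartheta\le1$ with
the following property. For all $N\ge1$ and $L\ge1/\vartheta$, at most $cN^\e$
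rational points of height at most $N$ lie at distance less than $N^{-L}$ from
$X$ and at distance at least $N^{-\vartheta L}$ from $X^{\mathrm{alg}}$.
\end{theorem}

For moderately small values an elementary count is enough.

\begin{lemma}
\label{lemma:sublevel}
There is a constant $C_0$ such that for all $G$, with $N=|G|$, and all
$0<\e,\rho\le1$,
\[
  \#\bigl\{\z\in G:|f(\z)|\le\e,\ \Psi(\z)\ge\rho\bigr\}
  \ll N^{1-1/d}+N(\e\rho^{-C_0})^{1/k}.
\]
\end{lemma}
\begin{proof}
For $x\in\TT^d$ and a unit vector $u\in\RR^d$, put
\[
  F(t)=f(x\,\ee(tu))\quad\text{and}\quad J=\max_{0\le j<k}|F^{(j)}(0)|.
\]
The function $F$ is killed by the operator $\prod_m(d/dt-2\pi i\,m\cdot u)$, which
has order $k$ and bounded coefficients. If $J=0$, then $F=0$, so $\Psi(x)=0$. The
\L ojasiewicz inequality \cite[Corollary~2.6.7]{BCR} on the compact set of pairs
$(x,u)$ therefore gives $J\gg\Psi(x)^{C_0}$ for some $C_0$. The differential
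equation also gives a constant $0<c\le1$ such that
$|F^{(j)}(t)-F^{(j)}(0)|\le J/2$ for $j<k$ and $0\le t\le c$. Hence there are a
$j<k$ and a complex number $\omega$ of modulus one with
\begin{equation}
  \label{eqn:derivative}
  \operatorname{Re}\bigl(\omega F^{(j)}(t)\bigr)\ge J/2
  \quad\text{for $0\le t\le c$.}
\end{equation}

Let $S$ be the set to be counted. The lattice $\ee^{-1}(G)$ has covolume $1/N$, so
it has a non-zero vector $v$ with $|v|\ll N^{-1/d}$. Take $u=v/|v|$ and
$I=\lceil c/|v|\rceil$. Fix $\z\in G$, and suppose that $\z\,\ee(iv)\in S$ for $s>k$
values of $i$ with $0\le i<I$. Let $x$ be the first of these points. Then
$J\gg\rho^{C_0}$, and $|F|\le\e$ at $s$ points of $[0,c]$ that are at least $|v|$
apart. Among them we can select $j+1$ that are at least
$\gamma=\lfloor(s-1)/k\rfloor\,|v|$ apart.

The $j$th divided difference of $\operatorname{Re}(\omega F)$ at the selected
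points is $O(\e\gamma^{-j})$, and by~\eqref{eqn:derivative} it is at least
$J/(2\,j!)$. Since $\gamma\le1$, we get $\gamma^k\ll\e\rho^{-C_0}$. So for every
$\z$,
\[
  s\ll1+(\e\rho^{-C_0})^{1/k}/|v|.
\]
The sum of $s$ over $\z\in G$ is $I|S|$, and dividing by $I$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:others}]
Put $N=|G|$, $\lambda=-\log|f|$, and $\psi=-\log\Psi$. Both functions are finite
on $G_\Sigma$. The main step is to prove that
\begin{equation}
  \label{eqn:tail}
  \lim_{T\to\infty}\ \limsup_{\delta(G)\to\infty}\ \frac1N
  \sum_{\substack{\z\in G_\Sigma\smallsetminus E(G)\\ \lambda(\z)>T}}
  \lambda(\z)=0.
\end{equation}
This is clear if $f$ has no zero on $\TT^d$, so we assume that it has one.

Let $X=\{\theta\in[-1,2]^d:f(\ee(\theta))=0\}$. By Ax's theorem~\cite{Ax}, the
image under $\ee$ of an analytic semialgebraic arc in $X$ is Zariski dense in a
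translate of a subtorus of positive dimension. This translate lies in $V$, and
hence in $Z$. Every point of $X^{\mathrm{alg}}$ is in the closure of such an arc,
so $\Psi\circ\ee$ vanishes on $X^{\mathrm{alg}}$.

Let $\vartheta$ be given by Theorem~\ref{theorem:Hab} for $X$ and $\e=1/(4d)$. By
the \L ojasiewicz inequality there is a $C_1$ such that for large $t$, every
$\theta\in[0,1)^d$ with $|f(\ee(\theta))|<e^{-t}$ is at distance less than
$e^{-t/C_1}$ from $X$. We set
\[
  A=4\max(C_0,\,C_1/\vartheta)
\]
and divide the points in~\eqref{eqn:tail} into three classes.

\smallskip\noindent\emph{Points with $\psi\ge\lambda/A$.}\enspace
With $T'=T/(2A)$, each has $\lambda\le2A(\psi-T')^+$. Now
\[
  (\psi-T')^+=\max(\log\Psi,-T')-\log\Psi.
\]
Proposition~\ref{proposition:basic}(b) and Theorem~\ref{theorem:LSV} show that the
sum of this function over $\{\z\in G:\Psi(\z)\ne0\}$ is
$N\int_{\TT^d}(\psi-T')^++o(N)$. The integral tends to zero as $T\to\infty$.

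The other points lie in the sets
\[
  S_t=\{\z\in G_\Sigma:t<\lambda(\z)\le2t,\ \psi(\z)<2t/A\},
\]
where $t=T,2T,4T,\ldots$ and $t\le N^{1-1/(3d)}$.

\smallskip\noindent
\emph{Points of $S_t$ with $t\le(C_1/\vartheta)\log N$.}\enspace
Lemma~\ref{lemma:sublevel} with $\e=e^{-t}$ and $\rho=e^{-2t/A}$ gives
$|S_t|\ll N^{1-1/d}+Ne^{-t/(2k)}$. The total contribution is
\[
  \ll N^{1-1/d}\log N+NTe^{-T/(2k)}.
\]

\smallskip\noindent
\emph{Points of $S_t$ with $t>(C_1/\vartheta)\log N$.}\enspace
Put $L=t/(C_1\log N)$, so $L>1/\vartheta$. Write $\z\in S_t$ as $\ee(\theta)$ with
$\theta\in[0,1)^d$. Then $\theta$ is rational of height at most $N$, and it is at
distance less than $N^{-L}$ from $X$. If it were within $N^{-\vartheta L}$ of
$X^{\mathrm{alg}}$, we would have
\[
  \psi(\z)\ge\vartheta t/C_1-O(1)\ge4t/A-O(1).
\]
For large $t$ this contradicts $\z\in S_t$. So Theorem~\ref{theorem:Hab} gives
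$|S_t|\ll N^{1/(4d)}$, and the total contribution is
\[
  \ll N^{1/(4d)}N^{1-1/(3d)}=o(N).
\]
This proves~\eqref{eqn:tail}.

Finally, a subgroup $G'$ containing the $q$th powers has
$\delta(G')\ge\delta(G)/q$. Let $\phi_T=\max(\log|f|,-T)$. Applying
Proposition~\ref{proposition:basic}(b) to $G$ and $G'$ gives
\[
  \sum_{\z\in S}\phi_T(\z)=|S|\int_{\TT^d}\phi_T+o(N)\ge|S|\,\m(f)-o(N).
\]
For fixed $T$, deleting $E(G)$ and the points outside $G_\Sigma$ changes the sum by
$o(N)$. Since $\log|f|=\phi_T-(\lambda-T)^+$, the proposition now follows
from~\eqref{eqn:tail}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Growth of Torsion Products in Towers}
\label{section:towers}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proof}[Proof of Theorem~\ref{theorem:product}]
We keep $\Sigma$ and $D$ from Section~\ref{section:others}. Let $q\nmid D$ be a
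power of the prime $\ell$, let $n$ be the exponent of $G$, and put
\[
  S_1=\{\z\in G:\z^{n/q}=1\},\qquad S_2=\{\z\in G:\z^{n/\ell}\ne1\}.
\]
Both sets are Galois stable and are of the type allowed in
Proposition~\ref{proposition:others}. The group $G/S_1$ is killed by $q$ and is
generated by $d$ elements, while $S_2$ is the complement of a proper subgroup.
So both sets have at least $q^{-d}|G|$ elements.

Let $\z\in S_1$ and $\z'\in S_2$. The $\ell$-part of $\ord(\z')$ is at least $q$
times that of $\ord(\z)$, so $\ord(\z')$ does not divide $D\ord(\z)$. By
Theorem~\ref{theorem:repulsion}, once $|G|$ is large, $E(G)$ misses one of the two
sets. Call that set $S$. Propositions~\ref{proposition:basic}(a)
and~\ref{proposition:others} give
\[
  \log W(f,G)\ge\log W(f,S\cap G_\Sigma)\ge|S|\,\m(f)-o(|G|).
\]
Since $\m(f)\ge0$, this proves the theorem.
\end{proof}

For towers we can dispense with non-degeneracy.

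\begin{proposition}
\label{proposition:tower}
Let $f\in R$ be irreducible, and let $G_1\subseteq G_2\subseteq\cdots$ be the
groups attached to a tower.
\begin{itemize}
\item[\textup{(a)}] There is a $c>0$ such that
$\log W(f,G_i)\ge(c\,\m(f)-o(1))|G_i|$.
\item[\textup{(b)}] In a $\ZZ_p$-tower, for each $\e>0$ we have
$\log W(f,G_i)\ge(\m(f)-\e)p^i$ for all but $O(\log K)$ of the indices $i\le K$.
\end{itemize}
\end{proposition}
\begin{proof}
If $f$ has one term, then $\log W(f,G)=\m(f)|G|$. Otherwise the components of
$\{f=0\}$ are Galois conjugate. Subtori are defined over $\QQ$, so their
stabilizers have a common identity component. After a monomial change of
coordinates and multiplication by a unit, $f$ is therefore a non-degenerate
polynomial in $x_1,\ldots,x_r$ for some $r\ge1$.

Let $\pi$ be the projection to $\GG_m^r$. The groups $\pi(G_i)$ again come from a
tower, and
\[
  \frac{\log W(f,G_i)}{|G_i|}=\frac{\log W(f,\pi(G_i))}{|\pi(G_i)|}.
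\]
In a $\ZZ_p$-tower, $\bigcup G_i$ is isomorphic to $\mu_{p^\infty}$. The kernel of
$\pi$ on it is a proper subgroup, hence finite. So the projected tower is a
$\ZZ_p$-tower after a shift of the index. Thus we may assume that $f$ is
non-degenerate.

(a) The exponents of the $G_i$ divide one another and tend to infinity. So some
prime power $q\nmid D$ divides all but finitely many of them, and
Theorem~\ref{theorem:product} applies.

(b) Put $\e'=\e/(2D\log\|f\|)$. Call $i$ \emph{bad} if $E(G_i)$ contains a point
of order greater than $\e'p^i$. If $i$ is large and not bad, then the union $O$ of
the Galois orbits of the points of $E(G_i)$ has at most $D\e'p^i$ elements. By
Propositions~\ref{proposition:basic}(a) and~\ref{proposition:others},
\begin{align*}
  \log W(f,G_i)&\ge\log W\bigl(f,(G_i)_\Sigma\smallsetminus O\bigr)\\
  &\ge(\m(f)-o(1))p^i-|O|\log\|f\|\ \ge\ (\m(f)-\e)p^i.
\end{align*}

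It remains to count the bad indices. Suppose that $i$ and $j$ are bad, with $i$
large and $i<j\le(1+\frac1{6d})i$. Because
\[
  \Bigl(1+\frac1{6d}\Bigr)\Bigl(1-\frac1{2d}\Bigr)<1-\frac1{3d},
\]
both $E(G_i)$ and $E(G_j)$ lie in $E_{p^j}$. Theorem~\ref{theorem:repulsion} gives
$\e'p^j<Dp^i$, so $j-i$ is bounded. Thus an interval $[i,(1+\frac1{6d})i]$ that
starts at a large bad index contains a bounded number of bad indices. The large
bad indices up to $K$ are covered by $O(\log K)$ such intervals.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Common Divisors at Torsion Points}
\label{section:gcd}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

To pass from polynomials to modules, we need to know that coprime polynomials have
nearly coprime values. This is close to Le's theorem~\cite{Le} that pseudo-null
modules contribute negligible torsion. We prove the form that we need.

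Let $B=B(G,\Sigma)$ be the image of $R$ under evaluation at the points of
$G_\Sigma$. Since $G_\Sigma$ is Galois stable, $B$ is a free $\ZZ$-module with
$B\otimes\CC\cong\CC^{G_\Sigma}$. If $g\in R$ has no zero on $G_\Sigma$, then $g$
is not a zero divisor in $B$, and taking its determinant gives
\begin{equation}
  \label{eqn:index}
  |B/gB|=W(g,G_\Sigma).
\end{equation}

\begin{proposition}
\label{proposition:gcd}
Let $g,u\in R$ be non-zero with no common irreducible factor, and let $\e>0$.
There is a $\Sigma_0$ such that for all $\Sigma\supseteq\Sigma_0$ and all $G$,
\[
  \bigl|B/(g,u)B\bigr|\le e^{\e|G|}.
\]
\end{proposition}

The proof uses an auxiliary polynomial.

\begin{lemma}
\label{lemma:siegel}
With $g$ and $u$ as above, there is a constant $C$ such that for every
$\nu\ge2$, the ideal $(g^\nu,u^\nu)$ contains a non-zero $P$ with
$\|P\|\le\nu^C$.
\end{lemma}
\begin{proof}
We may assume that $(g,u)\ne R$. The minimal primes $\gp$ of $(g,u)$ then have
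height two. As $R$ is Cohen--Macaulay, they are the only associated primes of
$(g^\nu,u^\nu)$; see \cite[Corollary~18.14]{Eis}. Choose $e$ with
$\gp^eR_\gp\subseteq(g,u)R_\gp$ for each of them. An element of $R$ that lies in
every $\gp^{2e\nu}R_\gp$ then lies in $(g^\nu,u^\nu)$. Taking a product over $\gp$,
we see that it suffices to find, for one prime $\gp$ of height two and every
$\nu\ge2$, a non-zero $P\in R\cap\gp^\nu R_\gp$ with $\|P\|\le\nu^C$.

We take $P$ to be the difference of two of the $2^{L^d}$ polynomials that have
coefficients in $\{0,1\}$ and degree less than $L$ in each variable. Then
$\|P\|\le L^d$, so we need $L$ to be bounded by a power of $\nu$.

Suppose first that $\gp$ contains a rational prime $p$. It also contains a
polynomial $h\not\equiv0\pmod p$, of degree $b$ say. Multiplication by $h^\nu$ is
injective modulo $p^\nu$. So for $L>b\nu$, the polynomials of degree less than $L$
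in each variable fall into at most
\[
  p^{\nu(L^d-(L-b\nu)^d)}=\exp\bigl(O(\nu^2L^{d-1})\bigr)
\]
classes modulo $(p^\nu,h^\nu)$. This is less than $2^{L^d}$ when $L$ is a large
multiple of $\nu^2$.

Suppose next that $\gp\cap\ZZ=0$. Then $d\ge2$, and the fraction field of $R/\gp$
is a finite extension of a rational function field $\QQ(y)$ in $d-2$ variables.
Fix a basis $\omega_1=1,\omega_2,\ldots,\omega_s$ of this extension. Let
$a\in\ZZ[y]$ be a common denominator for the matrices of multiplication by
$x_1,\ldots,x_d$. For an integer polynomial $Q$ of degree less than $L$ in each
variable, we can then write
\[
  a^{dL}(Q\bmod\gp)=\sum_j A_j\omega_j
\]
with $A_j\in\ZZ[y]$, $\deg A_j\ll L$, and $\|A_j\|\le e^{O(L)}\|Q\|$. Apply this to
all derivatives of order less than $\nu$ of our polynomials. These derivatives
have $\|Q\|\le L^{d+\nu}$, which is $e^{O(L)}$ if $L\ge\nu^2$. So their residues
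modulo $\gp$ take at most $\exp(O(\nu^dL^{d-1}))$ joint values. When $L$ is a large
multiple of $\nu^d$, we obtain a $P$ all of whose derivatives of order less than
$\nu$ lie in $\gp$. In characteristic zero this means that $P\in\gp^\nu R_\gp$, by
the Zariski--Nagata theorem \cite[Section~3.9]{Eis}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:gcd}]
Choose $\nu$ and $P$ as in Lemma~\ref{lemma:siegel} with $\|P\|\le e^{\e\nu}$.
Choose $\Sigma_0$ so that $gP$ vanishes at no $\Sigma_0$-generic torsion point.

Let $A_g$ and $A_u$ be the integer matrices of multiplication by $g$ and $u$ on
$B$. The order $\gamma$ of $B/(g,u)B$ is the greatest common divisor of the maximal
minors of $(A_g\mid A_u)$. Hence it divides every coefficient of
\[
  \det(A_g+tA_u)=\prod_{\z\in G_\Sigma}\bigl(g(\z)+tu(\z)\bigr).
\]
Let $v$ be a non-archimedean valuation of $\Qbar$. Gauss's lemma and the relation
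$P\in(g^\nu,u^\nu)$ give
\[
  v(\gamma)\le\sum_{\z\in G_\Sigma}\min\bigl(v(g(\z)),v(u(\z))\bigr)
  \le\frac1\nu\sum_{\z\in G_\Sigma}v(P(\z)).
\]
So $\gamma^\nu$ divides the positive integer $W(P,G_\Sigma)$, which is at most
$e^{\e\nu|G|}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Periodic Points and Homology}
\label{section:modules}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We can now prove the remaining results from the introduction. Note that
$I_\Gamma$ is the ideal of elements of $R$ that vanish on the corresponding group
$G$.

\begin{proof}[Proof of Theorem~\ref{theorem:equi}]
The Fourier coefficient of the Haar measure of $\Fix(\Gamma)$ at $z\in M$ is $1$
if $z\in I_\Gamma M$, and $0$ otherwise. The modules $I_{\Gamma_i}M$ decrease, so
the two assertions are equivalent.

By \cite[Theorems~3.1, 4.2, and~6.5]{LSW}, completely positive entropy means that
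each associated prime of $M$ is either $0$ or is generated by an irreducible $f$
with $\m(f)>0$. Suppose that $z\ne0$ lies in every $I_{\Gamma_i}M$. Its annihilator
is contained in an associated prime, and hence in an ideal $(f)$ with $f$
irreducible and $\m(f)>0$. (If that prime is $0$, take $f=2$.)

Thus $z$ is non-zero in $M_{(f)}$, which is a finite sum of cyclic modules over a
discrete valuation ring. So some homomorphism $M_{(f)}\to R_{(f)}/(f^e)$ does not
kill $z$. Clearing denominators gives a homomorphism $M\to R/(f^e)$ that sends $z$
to $f^ju$, with $j<e$ and $f\nmid u$. Therefore
\[
  f^ju\in(f^e)+I_{\Gamma_i}\quad\text{for all $i$.}
\]

Let $\e>0$. Choose $\Sigma$ so that Proposition~\ref{proposition:gcd} holds for $f$
and $u$, and so that $f$ has no $\Sigma$-generic torsion zero. In
$B=B(G_i,\Sigma)$ we may cancel $f^j$, which gives $u\in fB$.
By~\eqref{eqn:index},
\[
  W\bigl(f,(G_i)_\Sigma\bigr)=|B/fB|=|B/(f,u)B|\le e^{\e|G_i|}.
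\]
Proposition~\ref{proposition:basic}(a,b) now gives
$\log W(f,G_i)\le(\e+o(1))|G_i|$. For small $\e$ this contradicts
Proposition~\ref{proposition:tower}(a).
\end{proof}

\begin{remark}
Some hypothesis on the entropy is needed. For Ledrappier's example
$M=\ZZ[x^{\pm1},y^{\pm1}]/(2,1+x+y)$, we have $I_\Gamma M=M$ whenever the index of
$\Gamma$ is a power of $2$. Indeed, $\mathbb F_2[\ZZ^2/\Gamma]$ is then a local
ring in which $1+x+y$ is a unit.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{theorem:growth}]
We show that as $\delta(\Gamma)\to\infty$,
\begin{equation}
  \label{eqn:lower}
  \log t_M(\Gamma)\ge\sum_f e_f\log W(f,G)-o(|G|).
\end{equation}
Every term of the sum is non-negative, and $\m(\Delta_M)=\sum e_f\m(f)$. So~(a)
follows from~\eqref{eqn:lower} and Proposition~\ref{proposition:tower}(a). Part~(b)
follows from~\eqref{eqn:lower}, Proposition~\ref{proposition:tower}(b), and the
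upper bound in~\eqref{eqn:Le}.

We may assume that $\Delta_M$ is not a unit. Inverting all elements prime to
$\Delta_M$ turns $R$ into a principal ideal domain. Over that ring, $M$ is the sum
of a free module and the localization of
\[
  M_0=R/(g_1)\oplus\cdots\oplus R/(g_s),\qquad g_1\cdots g_s=\Delta_M.
\]
The module $M_0$ embeds in its localization. So after clearing denominators we
obtain maps $\alpha:M_0\to M$ and $\beta:M\to M_0$ such that $\beta\alpha$ is
multiplication by an element $u$ prime to $\Delta_M$.

Let $\e>0$. Choose $\Sigma$ so that Proposition~\ref{proposition:gcd} holds for
each pair $g_j,u$, and so that $\Delta_M$ has no $\Sigma$-generic torsion zero. Put
$w=\prod_{m\in\Sigma}(x^m-1)$, and let $J$ be the kernel of $R\to B$. Then
$wJ\subseteq I_\Gamma\subseteq J$, so we have maps
\[
  M_0/JM_0\xrightarrow{\ w\alpha\ }M/I_\Gamma M\xrightarrow{\ \beta\ }M_0/JM_0
\]
whose composition is multiplication by $uw$. The group
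$M_0/JM_0=\bigoplus B/g_jB$ is finite, so the first map takes its values in the
torsion subgroup. Hence
\[
  t_M(\Gamma)\ge\prod_{j=1}^s\frac{|B/g_jB|}{|B/(g_j,uw)B|}
  \ge\prod_{j=1}^s\frac{|B/g_jB|}{|B/(g_j,u)B|\cdot|B/wB|}.
\]
Since $\m(w)=0$, Proposition~\ref{proposition:basic}(d) gives
$|B/wB|=W(w,G)=e^{o(|G|)}$. By~\eqref{eqn:index}, the product of the numerators is
$\prod_fW(f,G_\Sigma)^{e_f}$. Using Propositions~\ref{proposition:gcd}
and~\ref{proposition:basic}(a,b), we obtain
\[
  \log t_M(\Gamma)\ge\sum_fe_f\log W(f,G)-(s\e+o(1))|G|.
\]
As $\e$ is arbitrary, this proves~\eqref{eqn:lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:homology}]
The cellular chains of $\tilde X$ form a complex $C_\bullet$ of finitely generated
free $R$-modules. Let $M=C_j/\partial C_{j+1}$. The quotient of $M$ by
$H_j(\tilde X,\ZZ)$ embeds in $C_{j-1}$, so $\Delta_M=\Delta$. In the same way, the
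quotient of $M/I_\Gamma M$ by $H_j(X_\Gamma,\ZZ)$ embeds in the free abelian group
$C_{j-1}/I_\Gamma C_{j-1}$. Thus $t_M(\Gamma)=|H_j(X_\Gamma,\ZZ)_\tors|$, and the
corollary follows from Theorem~\ref{theorem:growth} and~\eqref{eqn:Le}.
\end{proof}

\begin{remark}
Nesting was used to supply a fixed prime power dividing the exponents. Let $f$ be
irreducible and non-degenerate with $\m(f)>0$, and let $q\nmid D$ be a prime power.
For $M=R/(f)$, the same proofs, with Theorem~\ref{theorem:product} in place of
Proposition~\ref{proposition:tower}(a), give equidistribution and exponential
growth along any sequence such that $\delta(\Gamma_i)\to\infty$ and $q$ divides the
exponent of every $\ZZ^d/\Gamma_i$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further Questions}
\label{section:questions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

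Repulsion needs two very small values, so it cannot rule out a single one. The
following questions remain open for that reason.

\begin{question}
(\textbf{The Exact Rate}) Is the exceptional set in
Theorem~\ref{theorem:growth}(b) finite? More generally, does
$\log t_M(\Gamma_i)/[\ZZ^d:\Gamma_i]$ converge to $\m(\Delta_M)$ in every tower?
\end{question}

\begin{question}
(\textbf{Prime Index}) Let $\m(f)>0$. Can $f$ be a unit in $\ZZ[\ZZ^d/\Gamma]$ for
subgroups $\Gamma$ of prime index with $\delta(\Gamma)$ arbitrarily large? A
negative answer would follow from Ih's conjecture on integral torsion points;
see~\cite{DH}.
\end{question}

\begin{thebibliography}{99}

\bibitem{Ax}
J.~Ax, On Schanuel's conjectures, \emph{Ann. of Math. (2)} 93 (1971), 252--268.

\bibitem{BCR}
J.~Bochnak, M.~Coste, and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer,
Berlin, 1998.

\bibitem{BMZ}
E.~Bombieri, D.~Masser, and U.~Zannier, Anomalous subvarieties---structure
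theorems and applications, \emph{Int. Math. Res. Not.} 2007, Art. ID rnm057.

\bibitem{Cheng}
Q.~Cheng, Small sums of roots of unity: polylogarithmic exceptional sets and
conditional separation, arXiv:2610.27231.

\bibitem{Dim}
V.~Dimitrov, Convergence to the Mahler measure and the distribution of periodic
points for algebraic Noetherian $\ZZ^d$-actions, arXiv:1611.04664.

\bibitem{DH}
V.~Dimitrov and P.~Habegger, Galois orbits of torsion points near atoral sets,
\emph{Algebra Number Theory} 18 (2024), 1945--2001.

\bibitem{Duke}
W.~Duke, A combinatorial problem related to Mahler's measure, \emph{Bull. Lond.
Math. Soc.} 39 (2007), 741--748.

\bibitem{Eis}
D.~Eisenbud, \emph{Commutative Algebra with a View Toward Algebraic Geometry},
Springer, New York, 1995.

\bibitem{Hab}
P.~Habegger, Diophantine approximations on definable sets, \emph{Selecta Math.
(N.S.)} 24 (2018), 1633--1675.

\bibitem{HabGauss}
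P.~Habegger, The norm of Gaussian periods, \emph{Q. J. Math.} 69 (2018), 153--182.

\bibitem{Laurent}
M.~Laurent, \'Equations diophantiennes exponentielles, \emph{Invent. Math.} 78
(1984), 299--327.

\bibitem{Le}
T.~Le, Homology torsion growth and Mahler measure, \emph{Comment. Math. Helv.} 89
(2014), 719--757.

\bibitem{LSV}
D.~Lind, K.~Schmidt, and E.~Verbitskiy, Homoclinic points, atoral polynomials, and
periodic points of algebraic $\ZZ^d$-actions, \emph{Ergodic Theory Dynam. Systems}
33 (2013), 1060--1081.

\bibitem{LSW}
D.~Lind, K.~Schmidt, and T.~Ward, Mahler measure and entropy for commuting
automorphisms of compact groups, \emph{Invent. Math.} 101 (1990), 593--629.

\bibitem{Lueck}
W.~L\"uck, Approximating $L^2$-invariants by their classical counterparts,
\emph{EMS Surv. Math. Sci.} 3 (2016), 269--344.

\bibitem{Myerson}
G.~Myerson, How small can a sum of roots of unity be?, \emph{Amer. Math. Monthly}
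93 (1986), 457--459.

\bibitem{Schmidt}
K.~Schmidt, \emph{Dynamical Systems of Algebraic Origin}, Birkh\"auser, Basel,
1995.

\bibitem{SW}
D.~S. Silver and S.~G. Williams, Mahler measure, links and homology growth,
\emph{Topology} 41 (2002), 979--991.

\bibitem{Silverman}
J.~H. Silverman, Divisor divisibility sequences on tori, \emph{Acta Arith.} 177
(2017), 315--345.

\bibitem{Ward}
T.~Ward, Periodic points for expansive actions of $\ZZ^d$ on compact abelian
groups, \emph{Bull. London Math. Soc.} 24 (1992), 317--324.

\end{thebibliography}

\end{document}
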